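\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem{letterthm}{Theorem}
\renewcommand{\theletterthm}{\Alph{letterthm}}
\newtheorem{lettercor}[letterthm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\curlyA}{\mathcal{A}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\pos}{\operatorname{pos}}

\title{Measurable surface subgroups of hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Gromov asked whether a one-ended hyperbolic group $G$ must contain a surface subgroup. We prove an asymptotic and a measurable form of this statement, with no further hypothesis on $G$. First, $G$ has quasiconvex subgroups carried by compact surfaces whose boundary is arbitrarily short in comparison with their genus. Second, every closed hyperbolic surface group admits an invariant random map to $G$ that is Lipschitz and finite-to-one. Each property characterizes the hyperbolic groups that are not virtually free.
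\end{abstract}

Our subject is the following problem of Gromov.

\begin{question}\label{qu}
Must a one-ended hyperbolic group contain the fundamental group of a closed hyperbolic surface?
\end{question}

The known positive answers rely on additional structure. Kahn--Markovic \cite{KM}, Hamenst\"adt \cite{Ha} and Kahn--Rao \cite{KR} use homogeneous dynamics to treat uniform lattices of rank one. With the recently announced proof of Cannon's conjecture \cite{O1}, this covers the groups whose boundary is a 2-sphere. Calegari and Walker treat random groups \cite{CW}. Wilton \cite{W1}, extending work of Calegari \cite{Ca}, treats graphs of free groups with cyclic edge groups, and deduces that in the absence of 2-torsion only rigid groups need be considered. He has also found one-ended subgroups of infinite index in cubulated groups \cite{W2}.

These methods do not apply to a general rigid group, which may have property (T) and, according to \cite{O2}, need not be residually finite. The closest result that holds for all one-ended hyperbolic groups is due to Bonk and Kleiner: each contains a quasi-isometrically embedded copy of $\HH^2$ \cite{BK}. Their plane comes with no symmetry, and yields no subgroup.

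Our first theorem says that the surface relation can always be achieved up to an error that is negligible beside the genus.

\begin{letterthm}\label{thm:A}
Let $G$ be a one-ended hyperbolic group, with word length $|\cdot|$. For every $\epsilon>0$ there are $g\geq1$ and elements $a_1,b_1,\ldots,a_g,b_g$ that freely generate a quasiconvex subgroup of $G$ and satisfy
\[
\big|\,[a_1,b_1]\cdots[a_g,b_g]\,\big|\leq\epsilon g~.
\]
\end{letterthm}

Thus the ratio of boundary length to genus, taken over all $\pi_1$-injective compact surfaces in a classifying space for $G$, has infimum zero. Question \ref{qu} asks whether the infimum is attained.

We deduce Theorem \ref{thm:A} from a statement about closed surfaces. Gaboriau and Lyons \cite{GL} solved the measurable version of von Neumann's problem, in which homomorphisms are replaced by invariant random maps (see also \cite{Mo}). The next theorem does the same for Question \ref{qu}.

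\begin{letterthm}\label{thm:B}
Let $G$ be a one-ended hyperbolic group and let $\Gamma$ be a discrete cocompact group of isometries of $\HH^2$. There are constants $L,s$ and a random map $f:\Gamma\to G$ such that:
\begin{enumerate}[(i)]
\item for each $\gamma\in\Gamma$, the map $\gamma'\mapsto f(\gamma)^{-1}f(\gamma\gamma')$ has the same law as $f$;
\item $f$ is almost surely $L$-Lipschitz;
\item $\sum_{\gamma\in\Gamma}e^{-s|f(\gamma)|}<\infty$ almost surely; in particular, $f$ is finite-to-one.
\end{enumerate}
\end{letterthm}

A deterministic map with these properties is a homomorphism with finite kernel. In the language of \cite{DKLT}, the theorem makes $\Gamma$ an $L^\infty$-measure subgroup of $G$. The Lipschitz bound is essential, since surface groups are measure equivalent to free groups. With that bound, both theorems are sharp.

\begin{lettercor}\label{cor:C}
For a hyperbolic group $G$, the following are equivalent: $G$ is not virtually free; the conclusion of Theorem \ref{thm:A} holds; the conclusion of Theorem \ref{thm:B} holds.
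\end{lettercor}

To state the main technical result, let $X$ be a Rips complex for $G$. By a \emph{surface over $X$} we mean a triangulated surface without boundary, usually non-compact and disconnected, with a proper simplicial map to $X$; see Definition \ref{defn:surface}.

\begin{letterthm}\label{thm:D}
If $G$ is a one-ended hyperbolic group then there is a non-empty random surface $S$ over $X$, with $G$-invariant law, such that:
\begin{enumerate}[(i)]
\item the expected number of triangles of $S$ over each vertex of $X$ is finite;
\item every component of $S$ is a plane;
\item $S$ satisfies a linear isoperimetric inequality, with a non-random constant.
\end{enumerate}
\end{letterthm}

If $S$ were deterministic, the stabilizer of a component would act properly and cocompactly on a plane, and so would contain a surface subgroup. Theorem \ref{thm:D} therefore gives an invariant measure where Question \ref{qu} asks for a fixed point. We do not know how to remove the randomness, and we do not answer Question \ref{qu}. Our planes may be distorted, and Bowen has shown that invariant measures for surface groups, unlike those for free groups, need not give rise to periodic points \cite{Bo}. His construction of free subgroups of lattices, in the same paper, is a precursor of Theorem \ref{thm:A}.

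Here is the idea of the proof. As in \cite{Ca,W1}, the surfaces we want solve an extremal problem. We start with a random mod 2 cycle in $X$, realize it by a surface, and perform local surgeries that lower the energy $\area-\lambda\chi$. For large $\lambda$, a surface that admits no further surgery has bounded area per unit volume and no small handles. The difficulty is to show that the surface does not simply disappear, since $G$ may have no homology to protect it.

If some infinite 2-cycle in $X$ is not a boundary then Haar measure on the compact group of 2-cycles provides the protection. Otherwise we use a sweepout argument. If the surface always disappeared, the surgeries would give a local algorithm for filling 2-cycles. We show that such an algorithm yields one in every higher degree, which is impossible. This step is modelled on the filling arguments of Almgren \cite{Al} and Gromov \cite{Gr}, and is close in spirit to Lackenby's use of expansion and thin position in 3-manifolds \cite{Lac}. It needs small cycles to bound small chains. That is false for invariant random cycles in general, but true for factors of independent labels, because sparse factors are nearly hyperfinite.

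Section \ref{sec:rips} collects two facts about the Rips complex, and Section \ref{sec:random} contains the probabilistic tools. The obstruction to local filling is proved in Section \ref{sec:decoders}. Section \ref{sec:energy} studies the energy of a surface. Theorem \ref{thm:D} is proved in Section \ref{sec:planes}, Theorem \ref{thm:B} in Section \ref{sec:uniformization}, and Theorem \ref{thm:A} and Corollary \ref{cor:C} in Section \ref{sec:short}.

\section{Cycles in the Rips complex}\label{sec:rips}

Until Section \ref{sec:short}, $G$ is a one-ended hyperbolic group. Fix a word metric $d$ and an integer $\delta\geq1$ such that geodesic triangles are $\delta$-thin, and set $D=100\delta$. The simplices of the Rips complex $X$ are the subsets of $G$ of diameter at most $D$. This complex is contractible, locally finite and finite-dimensional \cite{CDP}.

Chains have coefficients in $\Z/2$ and \emph{may be infinite}, so a $k$-chain is any set of $k$-simplices. The resulting homology is dual to the compactly supported cohomology $H^*_c(X;\Z/2)$. The first lemma also follows from \cite{BM}, and is our only use of one-endedness.

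\begin{lemma}\label{lem:nonzero}
For some $k\geq2$, there is a $k$-cycle in $X$ that is not a boundary.
\end{lemma}
\begin{proof}
Since $X$ is simply connected and one-ended, $H^0_c=H^1_c=0$. Suppose that $H^*_c$ vanishes in all degrees. By downward induction on degree we construct a linear map $h$ on finitely supported cochains with $\partial^*h+h\partial^*=\mathrm{id}$. For each simplex $\sigma$, the cochain $\sigma+h\partial^*\sigma$ is a cocycle, and we choose $h\sigma$ to be a primitive. Up to translation only finitely many cocycles arise, so $h\sigma$ can be chosen within a uniform distance of $\sigma$. Hence $h$ extends to all cochains. But the identity $h\partial^*=\mathrm{id}$, in degree zero, fails for the constant function $1$.
\end{proof}

Linear isoperimetric inequalities in all degrees were proved by Lang \cite{Lan} and Mineyev \cite{Mi}. We need them mod 2, so we include a proof.

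\begin{lemma}\label{lem:iso}
There is an integer $C\geq1$ with the following properties.
\begin{enumerate}[(i)]
\item For $k\geq1$, every finite $k$-cycle $z$ bounds a chain with at most $C\#z$ simplices.
\item Every closed edge path of length $n\geq 1$, with constant edges allowed, bounds a triangulated disc that has at most $Cn$ triangles and is mapped simplicially to $X$.
\end{enumerate}
If the cycle or path lies in the ball $B(x,N)$ then the filling can be taken in $B(x,N+C)$.
\end{lemma}
\begin{proof}
We may take $x=1$. We randomize Rips's contraction. For $|v|\geq3D$, let $A(v)$ be the set of vertices within $\delta$ of a vertex $p$ that lies on a geodesic $[1,v]$ and satisfies $D/4\leq d(p,v)\leq D/2$. Each $v'\in A(v)$ is adjacent to $v$ and has $|v'|<|v|$. If $u$ is adjacent to $v$ and $|u|\leq|v|$, then thinness of the triangle $(1,u,v)$ gives $d(p,u)\leq 3D/4+\delta$, so $v'$ is adjacent to $u$.

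Place a particle at each vertex of $z$. At each step choose an occupied vertex $v$ farthest from $1$, and move all the particles at $v$ to a single uniformly random $v'\in A(v)$. Stop when all particles lie in $B(1,3D)$. Each step changes the image of $z$ by the boundary of a chain, which has at most one simplex for each simplex of $z$ that is still non-degenerate and has a particle at $v$.

Consider a non-degenerate simplex $\sigma$. Let $v$ be the farthest of its vertices and let $u$ be another, and suppose that $|v|\geq6D$. The point $w\in[1,v]$ with $|w|=|v|-2D$ lies within $\delta$ of $[1,u]$, so each of the two particles can reach $w$ in four moves. Neither leaves $w$ while the other is farther from $1$. So, whatever the past, with probability at least $\#B(1,D)^{-8}$ the simplex degenerates before any of its particles has made more than $2D$ further moves. If $|v|<6D$ then only boundedly many moves remain. The expected contribution of each simplex is therefore bounded. The final cycle is one of finitely many, and (i) follows.

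For (ii), apply the same process to the path. A move adds two triangles at each moving vertex, and an edge that degenerates is removed using one degenerate triangle. The final path is contracted inside a fixed finite subcomplex, at linear cost. A collar of degenerate triangles makes the diagram a genuine disc.
\end{proof}

We fix this constant $C$ for the rest of the paper.

\section{Random processes on $G$}\label{sec:random}

\subsection{Intensity}

A random object is \emph{invariant} if its law is $G$-invariant. When the members of an invariant random collection have positions in $G$, the \emph{intensity} of the collection is the expected number of members with position $1$. The mass transport principle says that $\E\sum_yF(1,y)=\E\sum_yF(y,1)$ for every invariant random function $F\geq0$ on $G\times G$. It implies that the intensity does not depend on how positions are invariantly assigned, and that intensities obey the usual rules of double counting. We write $\|c\|$ for the intensity of an invariant random chain $c$.

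A \emph{label field} is a family $V=(V_x)_{x\in G}$ of independent uniform random variables, and a \emph{factor} is a measurable equivariant function of a label field. Countably many independent label fields may be regarded as a single one. Labels can be used to order the vertices of each simplex, and to attach independent uniform variables to the simplices. We call a label field \emph{fresh} if it is independent of everything constructed so far.

\begin{definition}
A \emph{local rule} in degree $k$ is a measurable equivariant map $T$ that takes a $k$-cycle $z$ and labels $V$ to a $(k+1)$-chain $T(z,V)$, such that whether $\sigma$ belongs to $T(z,V)$ depends on $z$ only through the simplices within a fixed distance of $\sigma$.
\end{definition}

A local rule is Lipschitz: for jointly invariant $z,z',V$, the intensity $\|T(z,V)+T(z',V)\|$ is at most a constant multiple of $\|z+z'\|$.

\subsection{Local descent}\label{ss:descent}

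The following procedure will be applied first to cycles and then to surfaces. Let $\curlyA$ be a countable set. A \emph{state} is a point of $\curlyA^G$ that satisfies a given invariant constraint of finite range. The \emph{energy} is the formal sum of the translates of a function of finitely many coordinates, so two states that differ at finitely many points have a well defined difference in energy.

Fix a radius $R$. The \emph{gain} $a(x)\geq0$ is the largest decrease in energy that can be achieved by changing the state inside $B(x,R)$; the maximum exists in both applications. Choose $R'$ so large that changes in $R$-balls whose centres are more than $R'$ apart do not interact, through either the constraint or the energy.

A \emph{round} of descent uses a fresh label field. Each $x$ that has positive gain and has the smallest label in $B(x,R')$ makes a change realizing $a(x)$. The change is chosen by a fixed convention, translated to $x$. If the state takes values in a fixed finite subset of $\curlyA$ before the round, then it does so afterwards, for a larger subset. For an invariant random state of this kind, mass transport shows that
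\begin{equation}\label{eq:drop}
\text{a round lowers the expected energy per point by }\ \frac{\E\,a(1)}{\#B(1,R')}~.
\end{equation}

In both applications a state determines a cycle by a formula of finite range. A change inside a ball alters this cycle by a finite cycle, which we fill by a fixed convention. Adding up these fillings, we see that $n$ rounds change the cycle by the boundary of a chain that depends on the initial state only through a bounded range.

\subsection{Sparse factors}

Fr\k{a}czyk has shown that sparse factor subsets of exact groups are nearly hyperfinite \cite{Fr}, quantifying a theorem of Chifan and Ioana \cite{CI}. We need a version with multiplicities, which we derive from F\"ollmer's entropy formula \cite{Fo}. The only geometric input is property A \cite{HR,Ro}: for every $\eta>0$ there are $N$ and probability measures $\xi_x$ on $B(x,N)$, for $x\in G$, such that $\|\xi_x-\xi_{x'}\|_1\leq\eta$ whenever $d(x,x')\leq2D$.

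\begin{proposition}\label{prop:sparse}
For all $\epsilon,\Delta>0$ there are $\theta>0$ and $N$ with the following property. Consider a factor graph of valence at most $\Delta$ whose vertices have positions in $G$, such that adjacent vertices have positions at most $2D$ apart. Suppose that the number $m(x)$ of vertices with position $x$ is bounded, and that $\PP(m(1)>0)\leq\theta$. Then there is a jointly invariant random map $\pi:G\to G$, with $d(x,\pi(x))\leq N$, such that the edges joining positions with different images under $\pi$ have intensity at most $\epsilon\,\E\,m(1)$.
\end{proposition}
\begin{proof}
We may take the labels to be independent Brownian motions $(W^y_t)_{0\leq t\leq1}$, for $y\in G$. See \cite{RY} for the stochastic calculus that follows.

Let $f\geq0$ be a bounded function of the labels with $\E f>0$. Let $\PP^f$ be the probability measure with density $f/\E f$, and let $M^f_t$ be the conditional expectation of $f$ given the paths up to time $t$. On the event $f>0$, the continuous martingale $M^f$ never vanishes. The martingale representation theorem gives
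\[
dM^f_t=M^f_t\sum_{y\in G}u^f_t(y)\,dW^y_t~,
\]
which defines, on that event, an element $u^f$ of the Hilbert space $L^2([0,1];\ell^2G)$. By Girsanov's theorem, $\widetilde W=W-\int u^f$ is a family of independent Brownian motions under $\PP^f$. If $f\leq f'$ then It\^o's formula gives, under $\PP^f$,
\begin{equation}\label{eq:ito}
\log\frac{M^f_t\,\E f'}{M^{f'}_t\,\E f}=Z_t+\tfrac12\langle Z\rangle_t~,\qquad Z=\int(u^f-u^{f'})\cdot d\widetilde W~.
\end{equation}
Here $\langle Z\rangle_1=\|u^f-u^{f'}\|_2^2$. The left side of \eqref{eq:ito} is at most $\log(\E f'/\E f)$. Localizing and taking expectations, we obtain
\begin{equation}\label{eq:close}
\E\big[f\,\|u^f-u^{f'}\|_2^2\big]\leq2\,\E f\cdot\log\frac{\E f'}{\E f}\leq\E f'~.
\end{equation}
If $f'$ is constant then \eqref{eq:ito} reads $\log(f/\E f)=Z_1+\frac12\|u^f\|_2^2$. For $K>0$, Chebyshev's inequality for the stopped martingale gives $\PP^f(\langle Z\rangle_1\leq K,\ Z_1\geq K)\leq1/K$. Also $\PP^f(f\leq e^{2K}\E f)\leq e^{2K}\PP(f>0)$. Therefore
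\begin{equation}\label{eq:large}
\PP^f\big(\|u^f\|_2^2\leq K\big)\leq1/K+e^{2K}\PP(f>0)~.
\end{equation}

Let $\mu=\E\,m(1)$, which we may assume is positive, and let $u_x=u^{m(x)}$. Define a probability measure on $G$ by
\[
p_x(y)=\|u_x\|_2^{-2}\int_0^1(u_x)_t(y)^2\,dt~,
\]
and let $p_x$ be the point mass at $x$ if $u_x$ is zero or undefined. The family $(p_x)$ is equivariant, and $\|p_x-p_{x'}\|_1\leq4\|u_x-u_{x'}\|_2/\|u_x\|_2$.

For $x\neq x'$, let $e$ be the number of edges joining positions $x$ and $x'$. Apply \eqref{eq:close} with $f=e$, and with $f'$ equal to $\Delta m(x)$ and then to $\Delta m(x')$. This gives $\E[e\|u_x-u_{x'}\|_2^2]\leq4\Delta\mu$. By \eqref{eq:large} and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:tv}
\E\big[e\,\|p_x-p_{x'}\|_1\big]\leq\Delta\mu\big(2/K+2e^{2K}\theta+8/\sqrt K\big)~,
\end{equation}
where $e^{2K}$ denotes the exponential.

We now localize these measures, by setting $\nu_x=\sum_yp_x(y)\,y\xi_{y^{-1}x}$. This family is equivariant, $\nu_x$ is supported in $B(x,N)$, and $\|\nu_x-\nu_{x'}\|_1\leq\|p_x-p_{x'}\|_1+\eta$ when $d(x,x')\leq2D$. Take fresh independent exponential variables $(\tau_y)$, and let $\pi(x)$ be the point $y$ that minimizes $\tau_y/\nu_x(y)$. Given $\nu$, the probability that $\pi(x)=\pi(x')=y$ is at least $\min(\nu_x(y),\nu_{x'}(y))/\sum_w\max(\nu_x(w),\nu_{x'}(w))$. Summing over $y$, we find that $\pi(x)\neq\pi(x')$ with probability at most $\|\nu_x-\nu_{x'}\|_1$.

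Finally, sum \eqref{eq:tv} over $x'\in B(x,2D)$. The result follows on taking $\eta$ small, $K$ large, and then $\theta$ small.
\end{proof}

\section{Decoders}\label{sec:decoders}

The purpose of this section is to show that no local rule comes close to filling all invariant random 2-cycles.

\begin{definition}
Let $\mathcal Z$ be a class of factor $k$-cycles. A \emph{decoder} for $\mathcal Z$ is a measurable equivariant map $T$, from $k$-cycles and labels to $(k+1)$-chains, such that the following hold when $V$ is fresh.
\begin{enumerate}[(i)]
\item For every $z\in\mathcal Z$, almost surely $\partial T(z,V)=z$.
\item For $z,z'\in\mathcal Z$ that are factors of a common label field, $\|T(z,V)+T(z',V)\|$ tends to zero uniformly as $\|z+z'\|$ tends to zero.
\end{enumerate}
\end{definition}

A decoder sees the cycle $z$, but not the labels from which $z$ was made. This will be crucial.

\begin{lemma}\label{lem:small}
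There is $\theta_0>0$ such that, for every $k\geq2$, the class of factor $k$-cycles $z$ with $\|z\|\leq\theta_0$ has a decoder.
\end{lemma}
\begin{proof}
Since $X$ is finite-dimensional, we may fix $k$. We apply local descent, where the states are the $k$-cycles and the energy is the number of simplices.

Let $z$ be a factor $k$-cycle. Form a graph whose vertices are the simplices of $z$, each positioned at its first vertex, with an edge whenever two share a face of codimension one. Apply Proposition \ref{prop:sparse} with $\epsilon=1/(4C)$, and suppose that $\|z\|$ is at most the resulting $\theta$. Let $Q_x$ be the chain of simplices whose positions are sent to $x$ by $\pi$. Since $z$ is a cycle, $\#\partial Q_x$ is at most the number of edges of the graph that leave $Q_x$.

By Lemma \ref{lem:iso}, in degree $k-1\geq1$, we may replace $Q_x$ by a chain with the same boundary and at most $C\#\partial Q_x$ simplices. So with $R=N+D+C$ we have $a(x)\geq\#Q_x-C\#\partial Q_x$, and hence
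\[
\E\,a(1)\geq\|z\|-2C\epsilon\|z\|=\|z\|/2~.
\]
By \eqref{eq:drop}, a round multiplies the intensity by at most a fixed constant less than one. The new cycle is again a factor, so this can be repeated. All changes occur within a bounded distance of the cycle, so the filling chain added in a round has intensity at most a constant times that of the cycle.

The local rules $T_n$ given by the first $n$ rounds therefore converge exponentially fast, uniformly in $z$, and they converge almost surely by the Borel--Cantelli lemma. The limit fills $z$. It is a uniform limit of Lipschitz maps, so it is uniformly continuous.
\end{proof}

\begin{lemma}\label{lem:up}
Let $k\geq2$. If the class of all factor $k$-cycles has a decoder, then so does the class of all factor $(k+1)$-cycles.
\end{lemma}
\begin{proof}
Let $T$ be the given decoder. Replacing $T(z,V)$ by $T(z,V)+T(0,V)$, we may assume that $T(0,V)=0$. Let $y$ be a factor $(k+1)$-cycle. Use fresh labels to give each simplex a uniformly random colour in $\{1,\ldots,n\}$, and let $y_i$ be the part of $y$ with colour at most $i$. With a single fresh field $V$, set
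\[
Y_i=y_i+T(\partial y_i,V)\qquad(0\leq i\leq n)~.
\]
Each $Y_i$ is a factor cycle, $Y_0=0$ and $Y_n=y$. We have $\|y_i+y_{i-1}\|=\|y\|/n$, and $\|y\|$ is bounded independently of $y$. By the uniform continuity of $T$ we may therefore fix $n$, independently of $y$, so that $\|Y_i+Y_{i-1}\|\leq\theta_0$ for all $i$.

Apply the decoder of Lemma \ref{lem:small} to each $Y_i+Y_{i-1}$ and add the results. The sum fills $y$, and depends only on $y$ and on fresh labels. It is built from finitely many uniformly continuous maps, so it is a decoder.
\end{proof}

\begin{proposition}\label{prop:obstruction}
There is $\theta_1>0$ such that at least one of the following holds.
\begin{enumerate}[(i)]
\item There is an invariant random 2-cycle $z$ such that $\|z+\partial c\|>\theta_1$ for every jointly invariant random 3-chain $c$.
\item For every local rule $T$ in degree two there is a factor 2-cycle $z$ such that $\|z+\partial T(z,V)\|>\theta_1$, where $V$ is fresh.
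\end{enumerate}
\end{proposition}
\begin{proof}
Let $z_0$ be a $k$-cycle that is not a boundary, with $k\geq2$, as in Lemma \ref{lem:nonzero}.

Suppose that $k=2$. There is a finitely supported cocycle $\zeta$ that pairs non-trivially with $z_0$. The 2-cycles form a compact group, on which $G$ acts by automorphisms. Let $z$ be distributed according to Haar measure. Then $z$ is invariant, and it pairs non-trivially with $\zeta$ with probability $1/2$. Hence $z+\partial c$ meets the support of $\zeta$ with probability at least $1/2$, and (i) follows.

Suppose that $k\geq3$, and that (ii) fails for $\theta_1=\theta_0$. Then some local rule reduces every factor 2-cycle to one of intensity at most $\theta_0$. Following it by the decoder of Lemma \ref{lem:small} gives a decoder for all factor 2-cycles. By Lemma \ref{lem:up}, there are decoders for all factor cycles in every degree at least two.

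Let $T$ be such a decoder in degree $k-1$. Let $A$ be the random $k$-chain that contains each simplex independently with probability $1/2$. Then
\[
Y=A+T(\partial A,V)
\]
is a factor $k$-cycle, so it is almost surely a boundary. Replacing $A$ by $A+z_0$ preserves the law of $A$ and does not change $\partial A$. Therefore $Y+z_0$ has the same law as $Y$, and is also almost surely a boundary. This contradicts the choice of $z_0$.
\end{proof}

\section{The energy of a surface}\label{sec:energy}

\begin{definition}\label{defn:surface}
A \emph{triangle over $X$} is a copy of the standard triangle whose corners are marked by elements $x_0,x_1,x_2\in G$, not necessarily distinct, that span a simplex of $X$. Its \emph{position} is $x_0$. A \emph{surface over $X$} is a collection of such triangles, with a finite number $m(x)$ at each position $x$, whose sides are glued in pairs by maps that respect the marks.
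\end{definition}

Each vertex of such a surface $S$ has finite valence, so $S$ is a topological surface without boundary. It may be empty, disconnected or non-orientable. The images of its non-degenerate triangles add up to a 2-cycle $[S]$. Its \emph{dual graph} is trivalent, and adjacent triangles have positions at most $2D$ apart.

We number the triangles at each position, and record at $x$ their marks and gluings relative to $x$. This identifies the surfaces over $X$ with a closed invariant subset of $\curlyA^G$, for a countable discrete set $\curlyA$.

For an invariant random surface, $\area(S)=\E\,m(1)$ is the intensity of triangles, and $\chi(S)$ is the alternating sum of the intensities of vertices, edges and triangles. In this section $m$ is always bounded.

For a finite set $Q$ of triangles, $\partial Q$ is the set of their sides that are glued to triangles outside $Q$. Gluing $Q$ along its other sides gives a compact surface $\overline Q$ with $\#\partial Q$ boundary edges. To \emph{cap} $Q$ is to replace $\overline Q$ by a disc for each of its boundary circles, as in Lemma \ref{lem:iso}(ii). This adds at most $C\#\partial Q$ triangles, and changes the Euler characteristic by the number of discs minus $\chi(\overline Q)$.

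\subsection{Surgery}

Fix a positive integer $\lambda$. A surface is \emph{$\lambda$-large} if each component has at least $4\lambda$ triangles. We take the $\lambda$-large surfaces as the states for local descent, with energy
\[
E_\lambda=\area-\lambda\chi~.
\]
Both the constraint and the energy have finite range. A compact component $P$ has energy at least $\#P-2\lambda\geq\#P/2$. Gains are finite, because the triangles inserted in a ball form a compact surface whose closed components have positive energy, and whose other components are bounded in number and have Euler characteristic at most one. Gains are half-integers, so the maxima exist.

\begin{lemma}\label{lem:surgery}
If $R=R(\lambda)$ is large enough then the following holds. For every $\lambda$-large surface, and every set $Q$ of triangles with positions in $B(x,10D\lambda)$,
\[
a(x)\geq\tfrac12\#Q-C\#\partial Q~.
\]
\end{lemma}
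\begin{proof}
Cap $Q$, and delete any resulting components that have fewer than $4\lambda$ triangles. This changes the state within a distance of $x$ that depends only on $\lambda$. Both the decrease in energy and the claimed bound are additive over components, so we may assume that $Q$ lies in one component $P$.

If nothing of $P$ survives then $P$ is compact, and the energy falls by at least $\#P/2\geq\#Q/2$. Otherwise the components $\overline Q_i$ of $\overline Q$ have $b_i\geq1$ boundary circles. Capping raises the Euler characteristic by
\[
\sum_i\big(b_i-\chi(\overline Q_i)\big)\geq2\sum_i(b_i-1)~,
\]
and breaks $P$ into at most $1+\sum_i(b_i-1)$ components. At least one of these survives, and each deleted one has Euler characteristic at most two. So $\chi$ does not decrease, while the area falls by at least $\#Q-C\#\partial Q$.
\end{proof}

We fix such a radius $R(\lambda)$, and write $\alpha(S)=\E\,a(1)$. Suppose that $\mathcal Q$ is a jointly invariant family of disjoint sets of triangles, and that each member has a centre in $G$ within $10D\lambda$ of all its positions. Applying the lemma to the union of the members with centre $1$ gives
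\begin{equation}\label{eq:partition}
\tfrac12\area(\mathcal Q)\leq C\,\ell(\mathcal Q)+\alpha(S)~,
\end{equation}
where $\area(\mathcal Q)$ and $\ell(\mathcal Q)$ are the intensities of the triangles and of the boundary sides of the members.

\subsection{Area and Euler characteristic}

The next lemma is a version for invariant random surfaces of the separator theorem of Gilbert, Hutchinson and Tarjan \cite{GHT}; compare \cite{AHNR}. All choices below are made invariantly, using extra labels.

\begin{lemma}\label{lem:cotree}
Let $t,u\geq1$ be integers, and let $S$ be an invariant random surface whose components have at least $u$ triangles. Choose a maximal set of vertices at pairwise distances greater than $2t+2$ in the 1-skeleton, and let $\nu$ be its intensity. Then
\[
\beta:=-\chi(S)+\nu+\area(S)/u\geq0~,
\]
and there is an invariant partition $\mathcal Q$ of the triangles into sets of diameter at most $4u$ in the dual graph, with $\ell(\mathcal Q)\leq(8t+10)\beta$.
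\end{lemma}
\begin{proof}
Call the chosen vertices \emph{roots}. Let each other vertex select an edge leading closer to the roots. The selected edges form a spanning forest $F$ of finite rooted trees, of depth at most $2t+2$.

Deleting the edges that cross $F$ does not disconnect any component of the dual graph, since a path can go around a finite tree. In what remains of the dual graph, choose a maximal set of triangles at pairwise distances greater than $2u$. Its intensity is at most $\area(S)/u$. As before, it is the set of roots of a spanning forest $F^*$, of depth at most $2u$. Let $\mathcal Q$ be the partition into the trees of $F^*$.

Call an edge of $S$ \emph{spare} if it neither lies in $F$ nor crosses $F^*$. A finite tree has one more vertex than it has edges, so the intensity of spare edges is $-\chi(S)$ plus the intensities of the two sets of roots. It is therefore at most $\beta$, and in particular $\beta\geq0$.

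Let $K$ be the union of the spare edges and the paths in $F$ from their endpoints to the roots. Its edges have intensity at most $(4t+5)\beta$. If an edge of $F$ is not in $K$, then no spare edge meets the subtree below it. Going around that subtree, we join the two sides of the edge by a path in $F^*$. Hence every boundary side of a member of $\mathcal Q$ lies on an edge of $K$, and the bound follows.
\end{proof}

\begin{lemma}\label{lem:area}
Let $S$ be an invariant random $\lambda$-large surface.
\begin{enumerate}[(i)]
\item $\frac12\area(S)\leq E_\lambda(S)\leq2\lambda\area(S)$.
\item There is a constant $C_1$ such that, for all sufficiently large $\lambda$,
\[
\area(S)\leq C_1\big(E_\lambda(S)/\lambda+\alpha(S)\big)~.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
In the setting of Lemma \ref{lem:cotree}, choose a triangle at each root. The balls of radius $t$ about these triangles in the dual graph are disjoint.

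The upper bound in (i) holds because $-\chi\leq\area/2$. The lower bound holds for each compact component. For the union of the non-compact components, each of the disjoint balls has at least $t$ triangles, so $\nu\leq\area/t$. Letting $t$ and $u$ tend to infinity in the inequality $\beta\geq0$, we see that this union has $\chi\leq0$. This proves (i).

For (ii), let $h=1/(12C)$, and choose $t$ and then $u$ so that
\[
C(8t+10)\big((1+h)^{-t}+1/u\big)\leq1/4~.
\]
Let $\lambda$ be large compared with $t$ and $u$. Consider the concentric dual balls $B_0\subseteq\cdots\subseteq B_t$ at a root. Either $\#B_t\geq(1+h)^t$, or $\#B_{i+1}<(1+h)\#B_i$ for some $i<t$. In the second case $\#\partial B_i\leq3h\#B_i=\#B_i/(4C)$. By \eqref{eq:partition}, applied to these balls $B_i$, the roots of the second kind have intensity at most $4\alpha(S)$. Hence
\[
\nu\leq(1+h)^{-t}\area(S)+4\alpha(S)~.
\]
Now apply \eqref{eq:partition} to the partition of Lemma \ref{lem:cotree}. It gives
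\[
\tfrac12\area(S)\leq C(8t+10)\big(-\chi(S)+4\alpha(S)\big)+\tfrac14\area(S)+\alpha(S)~.
\]
Since $-\chi(S)\leq E_\lambda(S)/\lambda$, the result follows.
\end{proof}

\section{Random planes}\label{sec:planes}

We now combine the last two sections to find surfaces that are nearly local minima of the energy, and are neither too dense nor too sparse.

\begin{proposition}\label{prop:quiet}
There are constants $A,\theta_2>0$ such that, for every sufficiently large $\lambda$, there is an invariant random $\lambda$-large surface $S_\lambda$ with
\[
\area(S_\lambda)\leq A~,\qquad\PP(m(1)>0)\geq\theta_2~,\qquad\alpha(S_\lambda)\leq\lambda^{-2}~.
\]
\end{proposition}
\begin{proof}
Given a 2-cycle $z$ and fresh labels, we build a surface $S^0$. Take one triangle for each simplex of $z$, with its corners ordered by the labels. An even number of sides lie over each edge of $X$; glue them in pairs, in the order given by the labels of the opposite corners. Then delete the components with fewer than $4\lambda$ triangles. Let $S^j$ be the result of $j$ rounds of descent. Each deleted component contributes a finite cycle of bounded size, so by \S\ref{ss:descent} there are local rules $T_j$ with
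\[
[S^j]=z+\partial T_j(z,V)~.
\]

Let $A_0$ be the intensity of the set of all 2-simplices of $X$. For any invariant random $z$, Lemma \ref{lem:area}(i) shows that the numbers $E_\lambda(S^j)$ form a non-increasing sequence in $[0,2\lambda A_0]$. By \eqref{eq:drop}, there is $n$, depending on $\lambda$ but not on $z$, such that $\alpha(S^j)\leq\lambda^{-2}$ for some $j\leq n$. For this $j$, Lemma \ref{lem:area}(ii) gives $\area(S^j)\leq A:=C_1(2A_0+1)$. It remains to choose $z$ so that $S^j$ is not too sparse.

In case (i) of Proposition \ref{prop:obstruction}, take the cycle $z$ provided there. Then $\|[S^j]\|>\theta_1$. Each simplex of $[S^j]$ has a vertex $x$ with $m(x)>0$, so $\PP(m(1)>0)$ is bounded below independently of $\lambda$.

In case (ii), take a factor $z$ for the rule $T_n$, so that $\|[S^n]\|>\theta_1$. The dual graph of $S^j$ is then a factor. Let $\theta$ and $N$ be given by Proposition \ref{prop:sparse}, with $\Delta=3$ and $\epsilon=1/(8C)$. We may assume that $N\leq10D\lambda$. Suppose that $\PP(m(1)>0)\leq\theta$ for $S^j$. The fibres of $\pi$ give a partition $\mathcal Q$ of the triangles with $\ell(\mathcal Q)\leq\area(S^j)/(4C)$. By \eqref{eq:partition}, $\area(S^j)\leq4\lambda^{-2}$. Therefore
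\[
\theta_1<\area(S^n)\leq2E_\lambda(S^n)\leq2E_\lambda(S^j)\leq4\lambda\area(S^j)\leq16/\lambda~,
\]
which is false for large $\lambda$. So $\PP(m(1)>0)>\theta$, and we may take $S_\lambda=S^j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:D}]
Once $m$ is bounded on $B(1,2D)$, there are only finitely many possibilities for the coordinate of a surface at $1$. The bound on area therefore makes the laws of the $S_\lambda$ tight. Pass to a subsequence that converges in law to an invariant random surface $S$. Then $\area(S)\leq A$ and $\PP(m(1)>0)\geq\theta_2$. Since $\alpha(S_\lambda)$ tends to zero, we have the following principle.

\begin{quote}
A cylinder set has probability zero for $S$ if, for all large $\lambda$, every $\lambda$-large surface in it has $a(1)\geq1/2$.
\end{quote}

There are countably many cylinder sets. By Lemma \ref{lem:surgery}, it follows that almost surely
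\begin{equation}\label{eq:cheeger}
\#Q\leq2C\#\partial Q\qquad\text{for every finite set $Q$ of triangles of $S$.}
\end{equation}
This is (iii). It also shows that no component of $S$ is compact.

Suppose that, with positive probability, some component $P$ is not simply connected. Choose an essential loop in its dual graph. Let $Q$ consist of the triangles on this loop, together with the finite components of their complement in the dual graph of $P$. Then $\overline Q$ is connected, has non-empty boundary, and is not a disc. So capping $Q$ raises the Euler characteristic by at least one. Every side in $\partial Q$ leads to an infinite component of the complement of $Q$.

It follows that there is a cylinder set of positive probability on which such a set $Q$ appears in a fixed place, and on which every side in $\partial Q$ leads to a complementary component with more than $2C\#\partial Q$ triangles. Consider a $\lambda$-large surface in this cylinder set, with $\lambda$ large. If one of these complementary components $Q_1$ has fewer than $4\lambda$ triangles, then Lemma \ref{lem:surgery} applies to $Q_1$. It gives $a(1)\geq1/2$, because $\#\partial Q_1\leq\#\partial Q$. Otherwise capping $Q$ produces a $\lambda$-large surface, and lowers the energy by at least $\lambda-C\#\partial Q$. In either case we contradict the principle above.

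Thus every component is non-compact and simply connected, so is a plane. Finally, condition on the invariant event that $S$ is non-empty.
\end{proof}

\section{Uniformization}\label{sec:uniformization}

Give each triangle the metric of a unit equilateral Euclidean triangle. Each component of $S$ then has a complete singular flat metric, and hence a conformal structure. The next lemma is an application of Ahlfors's length--area method.

\begin{lemma}\label{lem:conformal}
A triangulated plane $P$ that satisfies \eqref{eq:cheeger} is conformally equivalent to $\HH^2$. There is a constant $C_2$, depending only on $C$, such that each triangle has hyperbolic area at most $C_2$, and each hyperbolic disc of radius one has flat diameter at most $C_2$.
\end{lemma}
\begin{proof}
By \eqref{eq:cheeger} and the max-flow min-cut theorem, there is a real 1-cochain on $P$, bounded by $2C$, whose coboundary is $1$ on every positively oriented triangle. Its Whitney form is a bounded primitive of a constant multiple of the flat area form. By Stokes' theorem there is a constant $K$ such that the flat area of any piecewise smooth Jordan domain is at most $K$ times the length of its boundary.

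Let $\phi$ be a conformal embedding of the unit disc in $P$. Let $A(r)$ be the flat area of the image of $\{|z|<r\}$, and let $\ell(r)$ be the length of its boundary. By the Cauchy--Schwarz inequality, $\ell(r)^2\leq2\pi rA'(r)$. Hence $A(r)^2\leq2\pi K^2rA'(r)$, and integrating from $r$ to $1$ gives
\[
A(r)\leq2\pi K^2/\log(1/r)~.
\]
If $P$ were conformally equivalent to $\mathbb C$ then we could choose $\phi$ to make $A(1/2)$ arbitrarily large. So $P$ is conformally equivalent to $\HH^2$.

Now let $\phi$ be any uniformization. Since $A(2/3)$ is bounded, there is $r\in(1/2,2/3)$ for which $\ell(r)$ is bounded. Every flat ball of radius one contains a triangle, so a domain of bounded area lies within a bounded distance of its boundary. The image of $\{|z|<1/2\}$ therefore has bounded flat diameter. This image contains the hyperbolic disc of radius one about $\phi(0)$, which is an arbitrary point.

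Finally, consider a vertex of valence $q$. The sectors of radius $\sqrt3/2$ at its corners form a cone, which is conformally a disc and maps holomorphically to $P$. The subcone of radius $1/\sqrt3$ corresponds to the Euclidean disc of radius $\rho=(2/3)^{6/q}$. By the Schwarz--Pick lemma, each of its $q$ sectors has hyperbolic area at most $4\pi\rho^2/(q(1-\rho^2))$, which is bounded independently of $q$. Every triangle is covered by three such sectors.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Let $\Omega$ be the space of pairs $(S,\phi)$, where $S$ is a surface as in Theorem \ref{thm:D} and $\phi$ is a conformal or anticonformal homeomorphism from $\HH^2$ to a component of $S$. For each component, these maps $\phi$ form a torsor for the unimodular group $\mathrm{Isom}(\HH^2)$. Integrating Haar measure against the law of $S$ gives a $\sigma$-finite measure on $\Omega$. It is preserved by the commuting actions of $G$ and $\mathrm{Isom}(\HH^2)$.

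Fix $o\in\HH^2$, and let $\pos(\phi)\in G$ be the position of the triangle that contains $\phi(o)$. This is defined almost everywhere, and is $G$-equivariant. So $\{\pos=1\}$ is a fundamental domain for $G$. Its measure is proportional to the expected hyperbolic area of the triangles at $1$, which is positive and at most $C_2\area(S)$. After normalizing, we obtain a probability measure on $G\backslash\Omega$ that is invariant under $\mathrm{Isom}(\HH^2)$. Define
\[
f(\gamma)=\pos(\phi)^{-1}\pos(\phi\circ\gamma)\qquad(\gamma\in\Gamma)~.
\]
Property (i) follows from the invariance of the measure.

The simplicial map $S\to X$ is Lipschitz for the flat metric. By Lemma \ref{lem:conformal}, the triangles that meet a hyperbolic disc of radius one have positions a uniformly bounded distance apart. This gives (ii).

The discs of radius one about the points $\gamma o$ have bounded overlap, and each triangle has bounded hyperbolic area. So, when $\pos(\phi)=1$, the sum in (iii) is at most a constant multiple of $\sum_{x\in G}m(x)e^{-s|x|}$. If $s$ exceeds the exponential growth rate of $G$, this has finite expectation for the law of $S$. It is therefore finite almost everywhere on $\Omega$.
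\end{proof}

\section{Essential surfaces with short boundary}\label{sec:short}

In this section $G$ is any hyperbolic group that satisfies the conclusion of Theorem \ref{thm:B}. We take $\Gamma$ to be the reflection group of the regular right-angled pentagon, and identify its elements with the \emph{tiles} of the corresponding tiling of $\HH^2$. The geodesics that are unions of edges are called \emph{walls}. The distance between two tiles in the word metric is the number of walls that separate them. Let $f$, $L$ and $s$ be as in Theorem \ref{thm:B}.

We shall use three known results.
\begin{enumerate}[(a)]
\item Surface groups have property MD \cite{BT}. In particular, if $\Gamma_0$ is a surface group and $K$ is a finite set, then every invariant probability measure on $K^{\Gamma_0}$ is a weak limit of finitely supported invariant measures.
\item Finitely generated subgroups of surface groups are separable \cite{Sc}.
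\item Given quasigeodesic constants, there is $n_1$ such that every path in $G$ whose subpaths of length at most $n_1$ are quasigeodesics with those constants is a uniform quasigeodesic \cite[Chapter 3]{CDP}.
\end{enumerate}

The random map $f$ may compress some geodesics. By (iii) there are very few of these, and we shall cut through all of them with a sparse system of walls.

\begin{proposition}\label{prop:piece}
For every small $\eta>0$ there is a compact, connected, orientable surface $\Sigma$, tiled by $n$ right-angled pentagons, with the following properties.
\begin{enumerate}[(i)]
\item The boundary of $\Sigma$ is locally convex and has $\ell\leq15\eta n$ edges.
\item There is a homomorphism $\rho:\pi_1\Sigma\to G$ and an equivariant, $L$-Lipschitz, quasi-isometric embedding of the set of tiles of $\widetilde\Sigma$ in $G$.
\item Let $r=\lceil\log_2(1/\eta)\rceil$. Every ball of radius $r$ in the 1-skeleton of $\Sigma$ that misses $\partial\Sigma$ has at least $2^r$ vertices.
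\end{enumerate}
\end{proposition}
\begin{proof}
We choose constants in the following order.
\begin{itemize}
\item Choose an integer $J$ with $2(1-\eta)^J\leq\eta$, and set $\eta'=\eta/(8J+4)$.
\item Choose $M$ so that $\sum_\gamma e^{-s|f(\gamma)|}$ exceeds $M$ with probability less than $\eta'$.
\item Choose $\kappa>0$ with $q:=e^{s\kappa}(1-\eta)<1$, and then $n_0$ with $M\sum_{i\geq n_0}q^i\leq\eta'$.
\item Choose $n_1\geq\max(n_0,2)$ as in (c), for $L$-Lipschitz paths whose subpaths of length $i$ have endpoints at least $\kappa(i-n_0)$ apart.
\end{itemize}

Decorate each ordered pair $(p,p')$ of adjacent tiles with the element $f(p)^{-1}f(p')$. This is a $\Gamma$-invariant random decoration, with values in a finite set. For any such decoration, call a tile $p$ \emph{good} if the decoration of the ball $B(p,n_1)$ comes in this way from a function $f_p:B(p,n_1)\to G$ with
\[
f_p(p)=1\qquad\text{and}\qquad\sum_{p'\in B(p,n_1)}e^{-s|f_p(p')|}\leq M~.
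\]
Apply (a) to an orientable surface subgroup of finite index in $\Gamma$. We obtain a closed, orientable, tiled and decorated surface $Y$, possibly disconnected, in which the proportion of tiles whose lifts are not good is at most $\eta'$.

Passing to a finite cover does not change this proportion. By (b) and residual finiteness, we may therefore assume that balls of a radius much larger than $n_1$, $J$ and $r$ embed in $Y$, and that distinct walls of $\HH^2$ meeting such a ball project to distinct closed geodesics. We call these closed geodesics the walls of $Y$.

\emph{Select} each wall of $Y$ independently with probability $\eta$. Call a tile of $Y$ \emph{marked} if a lift $p$ is not good, or if there is a tile $p'$ at distance $i\in[n_0,n_1]$ from $p$ such that $|f_p(p')|<\kappa i$ and no lift of a selected wall separates $p$ from $p'$. If $p$ is good then at most $Me^{s\kappa i}$ tiles $p'$ satisfy $|f_p(p')|<\kappa i$. One at distance $i$ is unseparated from $p$ with probability $(1-\eta)^i$. So the expected proportion of marked tiles is at most $2\eta'$.

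The selected walls divide the other walls into \emph{segments}, some of which may be whole walls. Cut $Y$ along the selected walls, and along every segment that contains a side of a marked tile. Segments end only on selected walls, so every resulting piece has locally convex boundary. Each marked tile forms a piece by itself.

If an edge is cut then one of three things happens: its wall is selected; or, in one of the two directions along its wall, none of the next $J$ crossing walls is selected; or it lies within $J$ edges, along its wall, of a side of a marked tile. The expected proportions of edges of these three kinds are at most $\eta$, $2(1-\eta)^J$ and $4\eta'(2J+1)$. So for some selection the proportion of cut edges is at most $3\eta$. There are $5/2$ edges per tile, and each cut edge gives two boundary edges. Hence some piece $\Sigma$ satisfies (i). Since $\eta$ is small, $\Sigma$ is not a single tile, so it has no marked tiles. Property (iii) holds because the balls in question are copies of balls in the tiling of $\HH^2$.

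The universal cover $\widetilde\Sigma$ is a convex union of tiles in $\HH^2$. It therefore contains every shortest path of tiles between two of its tiles, and its interior meets no lift of a selected wall. All its tiles are good, so the decoration defines a homomorphism $\rho$ and an equivariant $L$-Lipschitz map $F$ from its tiles to $G$. None of its tiles is marked, so $d(F(p),F(p'))\geq\kappa i$ whenever $p$ and $p'$ are at distance $i\in[n_0,n_1]$. By the choice of $n_1$, the map $F$ is a quasi-isometric embedding.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Let $\Sigma$ and $\rho$ be as in Proposition \ref{prop:piece}. Since $\pi_1\Sigma$ is torsion-free, $\rho$ is injective. It takes finitely generated subgroups to quasiconvex subgroups of $G$.

If $\Sigma$ is closed, take cyclic covers of large degree in which a fixed one-holed torus lifts, and delete one lift. The remaining surfaces have unbounded genus and one boundary component of bounded length, as required. We may therefore assume that $\partial\Sigma$ is non-empty.

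There are at most $\ell$ corners, so the Gauss--Bonnet theorem gives $-\chi(\Sigma)\geq(n-\ell)/4$. There are at most $\ell$ boundary circles, so the genus $g$ of $\Sigma$ is at least $n/10$ when $\eta$ is small.

It remains to make the boundary connected. Choose a maximal set of vertices at pairwise distances greater than $2r$ in the 1-skeleton. The balls of radius $r$ about them are disjoint, and at most $\ell$ of these balls meet $\partial\Sigma$. By (iii), the set has at most $\ell+5n2^{-r}$ members. Join these vertices to each other in a tree pattern by paths of length at most $4r+1$, and join each boundary circle to one of them by a path of length at most $2r$. The total length is $O(\eta r n)$.

Collapse each boundary circle to a point, and choose a tree in the union of these paths that contains all the collapsed points. Cutting $\Sigma$ along the corresponding edges gives a $\pi_1$-injective subsurface of genus $g$ with one boundary circle, which is homotopic to an edge loop of length $O(\eta rn)$. Since $F$ is $L$-Lipschitz, the image of this loop under $\rho$ is conjugate to an element of length $O(L\eta rn)$.

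Take the images of standard generators for the subsurface, conjugated accordingly. The constant $L$ does not depend on $\eta$, and $\eta r$ tends to zero with $\eta$. The theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:C}]
If $G$ is not virtually free then, by Dunwoody's accessibility theorem \cite{Du}, it has a one-ended quasiconvex subgroup. Applying Theorem \ref{thm:B} to that subgroup gives the conclusion of Theorem \ref{thm:B} for $G$. We have just shown that this implies the conclusion of Theorem \ref{thm:A}.

Suppose that $G$ has a free normal subgroup $G_0$ of finite index. Let $\Sigma$ be a surface of genus $g$ with one boundary circle whose fundamental group embeds in $G$, and let $w$ be the image of the boundary. Some connected cover $\Sigma_0$, of degree $e$ say, maps $\pi_1$-injectively to a rose with fundamental group $G_0$. Translation lengths in $G$ and $G_0$ are comparable, so we may arrange that $\partial\Sigma_0$ has length $\ell\leq Ke|w|$, where $K$ depends only on $G$ and $G_0$.

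After a homotopy, the preimages of the midpoints of the edges form $\ell/2$ disjoint arcs. The complementary regions have trivial image in $G_0$, so they are discs. Hence
\[
e(2g-1)=-\chi(\Sigma_0)\leq\ell/2\leq Ke|w|/2~,
\]
and the conclusion of Theorem \ref{thm:A} fails for small $\epsilon$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Al} F.~J. Almgren. The homotopy groups of the integral cycle groups. \emph{Topology} 1 (1962).

\bibitem{AHNR} O. Angel, T. Hutchcroft, A. Nachmias and G. Ray. Hyperbolic and parabolic unimodular random maps. \emph{Geom. Funct. Anal.} 28 (2018).

\bibitem{BM} M. Bestvina and G. Mess. The boundary of negatively curved groups. \emph{J. Amer. Math. Soc.} 4 (1991).

\bibitem{BK} M. Bonk and B. Kleiner. Quasi-hyperbolic planes in hyperbolic groups. \emph{Proc. Amer. Math. Soc.} 133 (2005).

\bibitem{Bo} L. Bowen. Free groups in lattices. \emph{Geom. Topol.} 13 (2009).

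\bibitem{BT} L. Bowen and R. Tucker-Drob. On a co-induction question of Kechris. \emph{Israel J. Math.} 194 (2013).

\bibitem{Ca} D. Calegari. Surface subgroups from homology. \emph{Geom. Topol.} 12 (2008).

\bibitem{CW} D. Calegari and A. Walker. Random groups contain surface subgroups. \emph{J. Amer. Math. Soc.} 28 (2015).

\bibitem{CI} I. Chifan and A. Ioana. Ergodic subequivalence relations induced by a Bernoulli action. \emph{Geom. Funct. Anal.} 20 (2010).

\bibitem{CDP} M. Coornaert, T. Delzant and A. Papadopoulos. \emph{G\'eom\'etrie et th\'eorie des groupes}. Lecture Notes in Math. 1441, Springer, 1990.

\bibitem{DKLT} T. Delabie, J. Koivisto, F. Le Ma\^itre and R. Tessera. Quantitative measure equivalence between amenable groups. \emph{Ann. H. Lebesgue} 5 (2022).

\bibitem{Du} M.~J. Dunwoody. The accessibility of finitely presented groups. \emph{Invent. Math.} 81 (1985).

\bibitem{Fo} H. F\"ollmer. An entropy approach to the time reversal of diffusion processes. In \emph{Stochastic differential systems}, Springer, 1985.

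\bibitem{Fr} M. Fr\k{a}czyk. Infinitesimal containment and sparse factors of iid. Preprint, 2025.

\bibitem{GL} D. Gaboriau and R. Lyons. A measurable-group-theoretic solution to von Neumann's problem. \emph{Invent. Math.} 177 (2009).

\bibitem{GHT} J.~R. Gilbert, J.~P. Hutchinson and R.~E. Tarjan. A separator theorem for graphs of bounded genus. \emph{J. Algorithms} 5 (1984).

\bibitem{Gr} M. Gromov. Singularities, expanders and topology of maps. Part 2. \emph{Geom. Funct. Anal.} 20 (2010).

\bibitem{Ha} U. Hamenst\"adt. Incompressible surfaces in rank one locally symmetric spaces. \emph{Geom. Funct. Anal.} 25 (2015).

\bibitem{HR} N. Higson and J. Roe. Amenable group actions and the Novikov conjecture. \emph{J. Reine Angew. Math.} 519 (2000).

\bibitem{KM} J. Kahn and V. Markovic. Immersing almost geodesic surfaces in a closed hyperbolic three manifold. \emph{Ann. of Math.} 175 (2012).

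\bibitem{KR} J. Kahn and Z. Rao. Surface subgroups for cocompact lattices of isometries of $\HH^{2n}$. 2025.

\bibitem{Lac} M. Lackenby. Heegaard splittings, the virtually Haken conjecture and property $(\tau)$. \emph{Invent. Math.} 164 (2006).

\bibitem{Lan} U. Lang. Higher-dimensional linear isoperimetric inequalities in hyperbolic groups. \emph{Internat. Math. Res. Notices} (2000).

\bibitem{Mi} I. Mineyev. Higher dimensional isoperimetric functions in hyperbolic groups. \emph{Math. Z.} 233 (2000).

\bibitem{Mo} N. Monod. An invitation to bounded cohomology. \emph{Proceedings of the ICM}, Madrid, 2006.

\bibitem{O1} OpenAI. A modulus proof of Cannon's conjecture. Preprint, 2026.

\bibitem{O2} OpenAI. A torsion-free hyperbolic group that is not residually finite. Preprint, 2026.

\bibitem{RY} D. Revuz and M. Yor. \emph{Continuous martingales and Brownian motion}. Third edition, Springer, 1999.

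\bibitem{Ro} J. Roe. Hyperbolic groups have finite asymptotic dimension. \emph{Proc. Amer. Math. Soc.} 133 (2005).

\bibitem{Sc} P. Scott. Subgroups of surface groups are almost geometric. \emph{J. London Math. Soc.} 17 (1978).

\bibitem{W1} H. Wilton. Essential surfaces in graph pairs. \emph{J. Amer. Math. Soc.} 31 (2018).

\bibitem{W2} H. Wilton. Surface groups among cubulated hyperbolic and one-relator groups. \emph{Acta Math.}, to appear; arXiv:2406.02121.

\end{thebibliography}

\end{document}
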